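# Analytic discs determine the wedge of CR extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M\subset\mathbb C^N$ be any smooth generic submanifold. We prove that a characteristic covector lies outside the wave front set of every germ of CR function if and only if arbitrarily small attached analytic discs point against it. This determines the directions of wedge extension, the side of extension for hypersurfaces, and when all CR functions extend to a full neighbourhood. It also proves a conjecture of Nacinovich and Porten. We show further that attached discs fill the local polynomial hull, up to closure. Finally, no finite algebraic criterion in terms of brackets can replace ours: for polynomial hypersurfaces in $\mathbb C^3$, the side of extension is neither finitely determined nor semialgebraic.

## 1. Introduction

Write $Z=(z,w)\in\mathbb C^l\times\mathbb C^n=\mathbb C^N$ and $z=x+iy$. Let $M$ be a $C^\infty$ generic submanifold, given near $0$ by
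$$\rho(Z):=y-h(x,w)=0,\qquad h(0)=0,\quad dh(0)=0 .$$
Let $B_r$ be the open ball of radius $r$ about $0$, and put $K_r=M\cap\overline B_r$. All germs are taken at $0$. A CR germ *extends in the direction* $v\in\mathbb R^l\setminus0$ if it is the boundary value of a holomorphic function on a wedge $\{Z\in B_r:\rho(Z)\in V\}$, where $V\ni v$ is an open cone.

### Previous results

By Trépreau [Tr86], Tumanov [Tu] and Baouendi–Rothschild [BR90], all CR germs extend to some wedge exactly when $M$ is minimal. These theorems do not say which wedge.

Sufficient conditions for extension in a given direction come from:

- the Levi form [AH, BPo];
- the first nonvanishing brackets [BPi];
- sector and rays conditions on leading homogeneous terms [BF, BT84, FR, BZZ];
- semirigidity [BR87].

Baracco and Zampieri [BZ] extended the sector criterion to higher Hörmander numbers. Their aim was a precise description of the wedge, which they noted "has not yet been found". Converse statements were known for special classes, such as real-analytic tubes [BT82] and certain hypersurfaces of finite type [BT84, FR, BZ].

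Nacinovich and Porten [NP] proved that all CR germs extend to a full neighbourhood if and only if all germs of CR distributions are smooth. They described the geometric characterization of this property as "still wide open, even for real analytic hypersurfaces". They also conjectured that the $C^\infty$ wave front sets of all germs of CR distributions have the same union as their hypoanalytic wave front sets.

### New results

A *disc* is a $C^\infty$ map $A=(z,w):\overline\Delta\to\mathbb C^N$ that is holomorphic in the unit disc $\Delta$. It is *attached* if it maps the unit circle $\mathbb T$ into $M$. An attached disc with $A(1)=0$ has the *direction*
$$\nu(A)=\lim_{t\downarrow0}t^{-1}\operatorname{Im}z(1-t)\in\mathbb R^l .$$
Let $\Gamma_r$ be the convex cone generated by the directions of all such discs in $B_r$. No bound is imposed on their derivatives.

We identify $\xi\in\mathbb R^l$ with the characteristic covector $\xi\cdot dx$ at $0$. We write $WF$ and $WF^a$ for the $C^\infty$ and hypoanalytic wave front sets at $0$. Let $\sigma$ be normalized arc length on $\mathbb T$, and let $\|\cdot\|_\sigma$ be the norm of $L^2(\sigma)$.

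**Theorem 1.** *For $\xi\in\mathbb R^l\setminus0$ the following are equivalent.*

*(a) $\xi\in WF^a(f)$ for some germ $f$ of CR distribution.*

*(b) $\xi\in WF(f)$ for some germ $f$ of continuous CR function.*

*(c) For some $r>0$, every attached disc $A$ in $B_r$ with $A(1)=0$ satisfies $\xi\cdot\nu(A)\ge0$.*

*(d) For some $r,C>0$, every disc $A$ in $B_r$ with $A(0)=0$ satisfies*
$$\int\xi\cdot\rho(A)\,d\sigma\le C\,\|A\|_\sigma\,\|\rho(A)\|_\sigma .$$

*(e) For some $r,C>0$ and every $s>0$ there is a plurisubharmonic (psh) function $u_s$ on $B_r$ with*
$$u_s(0)=0,\qquad u_s\le-\xi\cdot\rho+C\big(s|Z|^2+|\rho|^2/s\big).$$

No minimality, finite type or rigidity is assumed. That small discs force extension is classical; see [Tu, Tr90, BRT]. The main new assertion is the converse: every direction of extension is produced by discs.

Let $\Sigma=\Sigma(M)$ consist of $0$ and the covectors satisfying Theorem 1.

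**Corollary 2.**

1. *All CR germs extend in the direction $v$ if and only if $v$ is interior to $\Gamma_r$ for every small $r>0$.*
2. *All CR germs extend to a full neighbourhood if and only if $\Gamma_r=\mathbb R^l$ for every small $r>0$.*
3. *The Nacinovich–Porten conjecture holds. Both unions equal $\Sigma\setminus0$, and $\Sigma$ is convex.*

Discs also describe the polynomial hull $\widehat K_r$.

**Theorem 3.**

1. *There is $c>0$ such that, for small $r$, every point of $\widehat K_{cr}$ is a limit of centres of discs attached to $K_r$.*
2. *If $\xi\in\Sigma$, there is $C$ such that $\widehat K_r\subset\{\xi\cdot y\ge-Cr|Z|\}$ for small $r$.*
3. *Let $l=1$. All CR germs extend to the side $\{\rho<0\}$ if and only if every $\widehat K_r$ contains a point $(-i\delta,0)$ with $\delta>0$.*

Section 6 derives criteria in terms of homogeneous models, which include the sector criterion. One might hope for a complete criterion given by finitely many inequalities between iterated brackets. There is none.

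**Theorem 4.**

1. *On the hypersurface of type $4$ in $\mathbb C^3$ given by*
$$y=\big(|w_1|^2-\sqrt2\operatorname{Re}w_1^2\big)^2-|w_1|^4|w_2|^2,$$
*all CR germs extend to a full neighbourhood. For every integer $k\ge3$, adding $|w_2|^{2k}$ to the right side destroys extension to the lower side.*
2. *Among real homogeneous polynomials $P$ of degree $10$ on $\mathbb C^2$, those for which all CR germs on $\{y=P(w)\}$ extend to the lower side form a set that is not semialgebraic.*

The main tool is Lemma 5. It corrects an almost attached disc to an attached one, with an $L^2$ estimate and with control of its diameter, however large its derivatives are. Section 8 extends Theorem 1 to all locally integrable structures.

## 2. Tools

We regard $h$ as a function of $Z$ independent of $y$. We work in a ball where $|dh(Z)|\le L|Z|\le1/10$. There $|\rho(Z)|\le2|Z|$ and
$$|h(Z)-h(Z')|\le L(|Z|+|Z'|)\,|Z-Z'|.\tag{2.1}$$
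We use the following published results.

**(T1) Wave front sets** ([BCT], [BR87, §6], [Tv]). For a germ $f$ of CR distribution, $WF(f)\subset WF^a(f)\subset\mathbb R^l\setminus0$. The germ extends in the direction $v$ if and only if $\xi\cdot v>0$ for all $\xi\in WF^a(f)$. It extends to a full neighbourhood if and only if $WF^a(f)=\emptyset$.

By [BT81], $f$ is obtained from a continuous CR germ by applying a power of the operator induced by $\sum\partial^2/\partial Z_j^2$. This operator does not enlarge $WF^a$.

**(T2) The FBI criterion** ([BCT]; see the statement in [EG, §2]). Put $X_\theta=M\cap\{\operatorname{Im}w=\theta\}$. Let $\chi$ be a cutoff with small support, equal to $1$ near $0$. Write $Z^2=\sum Z_j^2$ and $\langle\zeta\rangle=(\zeta^2)^{1/2}$. Fix any sufficiently small $s>0$ and set
$$F(Z,\zeta)=\int_{X_0}e^{\,i\zeta\cdot(Z-Z')-\langle\zeta\rangle(Z-Z')^2/s}\,\chi f\,dZ' .$$
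If $|F|\le Ce^{-|\zeta|/C}$ for $Z$ in a complex neighbourhood of $0$ and $\zeta$ in a complex conic neighbourhood of $(\xi,0)$, then $\xi\notin WF^a(f)$.

**(T3) Poletsky's theorem** [P]. If $b$ is continuous on a domain $\Omega$, then
$$u(Z)=\inf\Big\{\int b(A)\,d\sigma:\ A\text{ a disc in }\Omega,\ A(0)=Z\Big\}$$
is the largest psh minorant of $b$ (possibly $-\infty$). If $K\subset B_r$ is compact and $q\in\widehat K$, there are discs $A_j$ in $B_r$ with $A_j(0)=q$ and $\operatorname{dist}(A_j,K)\to0$ in $\sigma$-measure.

**(T4) The Ohsawa–Takegoshi theorem** ([OT], applied successively to coordinate hyperplanes). Let $\phi$ be psh on a ball about $0$ of any radius, with $\phi(0)=0$. There is a holomorphic $G$ on that ball with
$$G(0)=1,\qquad\int|G|^2e^{-2\phi}(1+|Z|^2)^{-2N}\le C_N .$$

We also use the measure $d\mu=2|1-\tau|^{-2}d\sigma$ on $\mathbb T$, with $L^2$ norm $\|\cdot\|_\mu$. Let $\alpha_t$ be an automorphism of $\Delta$ with $\alpha_t(0)=1-t$. The Poisson formula and dominated convergence give
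$$\lim_{t\downarrow0}\frac1t\int g\circ\alpha_t\,d\sigma=\int g\,d\mu\qquad\text{if }g=O(|1-\tau|^2).\tag{2.2}$$
In particular, an attached disc with $A(1)=0$ satisfies
$$\nu(A)=\int h(A)\,d\mu.\tag{2.3}$$

## 3. Attaching discs

**Lemma 5.** *There are $c,C>0$ depending only on $N$, and $r_0>0$ depending only on $N$ and a $C^3$ bound for $h$ on a fixed ball, with the following property. Let $r\le r_0$ and let $A_0$ be a disc in $B_{cr}$.*

*(i) There is an attached disc $A$ in $B_r$ with $\|A-A_0\|_\sigma\le C\|\rho(A_0)\|_\sigma$.*

*(ii) If $A_0(1)=0$, there is an attached disc $A$ in $B_r$ with $A(1)=0$ and $\|A-A_0\|_\mu\le C\|\rho(A_0)\|_\mu$.*

Bishop's equation is a contraction in $L^2$. The difficulty is that the Hilbert transform is unbounded on $L^\infty$, so the solution may leave the coordinate patch. We choose holomorphic coordinates in which $M$ is pinched along a sphere that a disc cannot cross.

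*Proof.* The estimates are invariant under dilation. After dilating by $10/r$ we may assume that $r=10$ and $\|h\|_{C^3(B_{10})}\le\varepsilon$, with $\varepsilon$ as small as we wish. Constants below depend only on $N$.

**Step 1: coordinates.** Let $a_0$ be the $\mathbb R^l$-valued harmonic function on the unit ball of $\mathbb R^l$ with boundary values $h(x,0)$. By Schauder's estimates, $|a_0|+|da_0|\le C\varepsilon$.

Apply the interior derivative estimates for harmonic functions to $da_0$. They show that the Taylor series of $a_0$ at $x$ converges on a complex ball of radius proportional to $1-|x|$, with differential $O(\varepsilon)$ there. So, for some $\gamma=\gamma(l)\in(0,1)$, the function $a_0$ extends holomorphically to the convex domain
$$D=\{x+iy:\ |y|<\gamma(1-|x|)\}$$
and is $C\varepsilon$-Lipschitz on $\overline D$. Put
$$a(z)=a_0(z)-a_0(0)(1-z\cdot z),\qquad\Psi(z,w)=\big(z+ia(z),\ (1-z\cdot z)\,w\big).$$
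The map $\Psi$ fixes $0$, is Lipschitz on $\overline D\times\{|w|\le1\}$, and sends this set into $B_{10}$. On this set
$$\rho\circ\Psi=y-k(z,w),\qquad k=h\circ\Psi-\operatorname{Re}a .$$

The function $k$ is $C\varepsilon$-Lipschitz, and $k(0)=0$. If $z=x$ is a real unit vector, then $\Psi(x,w)=(x+ih(x,0),0)$, so $k(x,w)=0$. Hence $|k|\le C\varepsilon(1-|x|)$.

Extend $k$ to all $z\in\mathbb C^l$ by $k(x+iy,w)=k(x^*+iy^*,w)$. Here $x^*$ is the point of the closed unit ball nearest to $x$, and $y^*$ is the point of the closed ball of radius $\gamma(1-|x^*|)$ nearest to $y$. For small $\varepsilon$, the extension is $\delta$-Lipschitz with $\delta=\gamma/10$, and
$$|k(z,w)|\le\delta\,(1-|x|)^+ .\tag{3.1}$$

On a fixed ball about $0$ we have $|d\Psi-I|\le1/2$. So, for small $c$, we can write $A_0=\Psi(z_0,w_0)$, where $(z_0,w_0)$ is a disc in $D\times\{|w|<1\}$. In case (ii) this disc vanishes at $1$.

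**Step 2: Bishop's equation.** Put $\tau_0=0$ in case (i) and $\tau_0=1$ in case (ii). For real $v\in W^{1,2}(\mathbb T)$, let $Sv$ be the holomorphic function with $\operatorname{Im}Sv=v$ on $\mathbb T$ and $\operatorname{Re}Sv(\tau_0)=0$. Then $\|(Sv)'\|_\sigma=\sqrt2\|v'\|_\sigma$. In case (i), also $\|Sv\|_\sigma\le\sqrt2\|v\|_\sigma$.

In case (ii), suppose $v(1)=0$. By Hardy's inequality, $Sv/(1-\tau)\in H^2$. Since $|1-\tau|^2=-(1-\tau)^2/\tau$ on $\mathbb T$,
$$\int(Sv)^2d\mu=-2\int\tau\Big(\frac{Sv}{1-\tau}\Big)^2d\sigma=0 .$$
Taking real parts gives $\|Sv\|_\mu=\sqrt2\|v\|_\mu$.

Let $\|\cdot\|$ denote the norm of the case under consideration, and define
$$z_{j+1}=\operatorname{Re}z_0(\tau_0)+S\,k(z_j,w_0).$$
In case (ii) all $z_j$ vanish at $1$. We have $z_1-z_0=-S\rho(A_0)$, and
$$\|z_{j+1}-z_j\|\le\sqrt2\,\delta\,\|z_j-z_{j-1}\|,\qquad\|z_{j+1}'\|_\sigma\le\sqrt2\,\delta\,(\|z_j'\|_\sigma+\|w_0'\|_\sigma).$$
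Thus $(z_j)$ converges in $\|\cdot\|$ and is bounded in $W^{1,2}$, so it converges uniformly. The limit $z$ is holomorphic, belongs to $C^{1/2}(\overline\Delta)$, and satisfies
$$\operatorname{Im}z=k(z,w_0)\ \text{ on }\mathbb T,\qquad\|z-z_0\|\le C\|\rho(A_0)\|.\tag{3.2}$$

**Step 3: the solution stays in $D$.** Fix a real unit vector $e$ and put $g=1-e\cdot z$. By (3.1), $|\operatorname{Im}g|\le\delta(\operatorname{Re}g)^+$ on $\mathbb T$. So $g(\mathbb T)\subset V\cup(-\infty,0]$, where $V$ is the sector $\{|\operatorname{Im}\zeta|\le\delta\operatorname{Re}\zeta\}$.

Both components of the complement of $V\cup(-\infty,0]$ are unbounded. By the argument principle, this set contains all of $g(\overline\Delta)$.

If $g$ is constant, then $\operatorname{Re}g=\operatorname{Re}g(\tau_0)>0$. Otherwise $g(\Delta)$ is open and lies in the interior of $V$. Then $\operatorname{Re}g^3>0$ in $\Delta$, and Harnack's inequality gives $|g(\tau)|^3\ge c_g(1-|\tau|)$ for some $c_g>0$. At a boundary zero $\tau_1$ we would have $|g(t\tau_1)|^3=O((1-t)^{3/2})$, a contradiction. Hence $\operatorname{Re}g>0$ on $\overline\Delta$.

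Since $e$ is arbitrary, $|\operatorname{Re}z|<1$. Now (3.1) gives $z(\mathbb T)\subset D$, and convexity gives $z(\overline\Delta)\subset D$.

Therefore $A=\Psi(z,w_0)$ is holomorphic, lies in $B_{10}$, and is attached to $M$. The required estimate follows from (3.2).

Finally, the continuous analytic disc $(\tau,z(\tau))$ has its boundary in the smooth manifold
$$\{(\tau,z)\in\mathbb T\times D:\ y=k(z,w_0(\tau))\},$$
which is totally real because $\delta$ is small. By the boundary regularity theorem [Ch], $z$ is smooth on $\overline\Delta$. ∎

The next lemma moves a base point from the centre of a disc to its boundary. The use of high powers of $\tau$ comes from [P].

**Lemma 6.** *Let $g_1,\dots,g_p$ be continuous on $\overline\Delta$, with $g_i(\zeta)=O(|\zeta|^2)$. For each $\varepsilon>0$ there is a disc $\beta:\overline\Delta\to\overline\Delta$ with $\beta(1)=0$ and*
$$\Big|\int g_i(\beta)\,d\mu-\int g_i\,d\sigma\Big|<\varepsilon\qquad\text{for all }i .$$

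*Proof.* Choose a closed arc $I\not\ni1$ with $\mu(I)=1$. Choose uniformly bounded, smooth, positive functions $m_j$ on $\mathbb T$ such that $|1-\tau|m_j\le1$ and $|1-\tau|m_j\to1_I$ almost everywhere. Let $\phi_j$ be $1-\tau$ times the outer function of modulus $m_j$.

The curves $(\tau,\tau^k)$ equidistribute in $\mathbb T^2$ as $k\to\infty$. The function $g_i(\zeta\phi_j(\tau))|1-\tau|^{-2}$ is bounded on $\mathbb T^2$ and continuous off $\{\tau=1\}$. Hence
$$\lim_{k\to\infty}\int g_i(\tau^k\phi_j)\,d\mu=\iint g_i(\zeta|\phi_j(\tau)|)\,d\sigma(\zeta)\,d\mu(\tau).$$
As $j\to\infty$, the right side tends to $\int g_i\,d\sigma$ by dominated convergence. Take $\beta=\tau^k\phi_j$ with $j$ and then $k$ large. ∎

## 4. Proof of Theorem 1

We prove (a)⇒(d)⇒(e)⇒(b) and (c)⇔(d). The implication (b)⇒(a) is part of (T1). We may assume $|\xi|=1$.

### (a)⇒(d)

By (T1) we may take $f$ continuous. Choose a small $R$ such that $f$ is defined near $K_{4R}$, and put $r=R/100$. Let $\chi$ be a function of $\operatorname{Re}Z'$ that equals $1$ for $|\operatorname{Re}Z'|\le R$ and is supported in $|\operatorname{Re}Z'|<2R$. Fix $s\in(0,s_0]$, where $s_0\le\min(R/4,\,1/(4L))$ is small enough for (T2).

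Since $\xi\in WF^a(f)$, there are $Z_k\to0$ and $\zeta_k$, with $\lambda_k=|\zeta_k|\to\infty$ and $\zeta_k/\lambda_k\to(\xi,0)$, such that the psh functions
$$u_k=\lambda_k^{-1}\log|F(\cdot,\zeta_k)|$$
satisfy $\liminf u_k(Z_k)\ge0$. We claim that, uniformly on $B_r$,
$$u_k\le b_s+o(1),\qquad b_s=-\xi\cdot\rho+\tfrac12L^2s|Z|^2+2|\rho|^2/s.\tag{4.1}$$

The real part of the exponent in $F$, divided by $\lambda_k$, converges uniformly to
$$\Phi=-\xi\cdot(y-y')+\frac{|\operatorname{Im}(Z-Z')|^2-d^2}{s},\qquad d=|\operatorname{Re}(Z-Z')| .$$
Given $Z\in B_r$, put $\theta=\operatorname{Im}w$. The form $f\,dZ'$ is closed on $M$. As in [BT81], Stokes' theorem therefore expresses $F$ as the same integral over $X_\theta$, plus an integral over the part of $\bigcup_{0\le t\le1}X_{t\theta}$ where $d\chi\ne0$.

On $X_\theta$ we have $\operatorname{Im}(Z-Z')=(\rho(Z)+e,0)$, where $e=h(Z)-h(Z')$. Both $|e|\le d/10$ and $|e|\le L(|Z|+d)d$ hold. Hence
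$$\Phi\le-\xi\cdot\rho(Z)+\frac{2|\rho(Z)|^2}{s}+L|Z|d-\frac{d^2}{2s}\le b_s(Z).$$
In the second integral, $d\ge R/2$ and $|\operatorname{Im}(Z-Z')|\le d/2$. There
$$\Phi\le\frac d2-\frac{3d^2}{4s}\le-\frac R2\le-|\rho(Z)|\le b_s(Z).$$
This proves (4.1).

Let $A$ be a disc in $B_r$ with $A(0)=0$. Apply the submean inequality to $u_k(Z_k+A)$ and let $k\to\infty$. We obtain $\int b_s(A)\,d\sigma\ge0$, that is,
$$\int\xi\cdot\rho(A)\,d\sigma\le\tfrac12L^2s\|A\|_\sigma^2+2\|\rho(A)\|_\sigma^2/s\qquad(0<s\le s_0).$$
If $\|\rho(A)\|_\sigma=0$, then (d) is trivial. Otherwise take $s=s_0\|\rho(A)\|_\sigma/(2\|A\|_\sigma)\le s_0$.

### (d)⇒(e)

Put $b=-\xi\cdot\rho+C(s|Z|^2+|\rho|^2/s)$. By (d), $\int b(A)\,d\sigma\ge0$ for every disc in $B_r$ centred at $0$. Also $b(0)=0$. By (T3), the largest psh minorant of $b$ vanishes at $0$.

### (e)⇒(b)

We may assume $r\le1$. For large $\lambda$ put $s=(\log\lambda)/\lambda$. On $B_{\lambda r}$ define
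$$\phi_\lambda(Z)=\lambda u_s(Z/\lambda),\qquad\rho_\lambda(Z)=\lambda\rho(Z/\lambda).$$
The maps $\rho_\lambda$ are $2$-Lipschitz and converge locally uniformly to $y$. By (e),
$$\phi_\lambda\le-\xi\cdot\rho_\lambda+C\frac{|\rho_\lambda|^2}{\log\lambda}+C\frac{|Z|^2\log\lambda}{\lambda^2}.\tag{4.2}$$
The last term tends to $0$ locally uniformly. It is also at most $C'\log(2+|Z|)$ on $B_{\lambda r}$, as one sees by treating $|Z|\le\sqrt\lambda$ and $|Z|\ge\sqrt\lambda$ separately.

Let $G_\lambda$ be given by (T4) for the weight $\phi_\lambda$. The submean inequality on unit balls gives
$$|G_\lambda(Z)|\le C(1+|Z|)^{2N}\exp\sup_{|Z'-Z|<1}\phi_\lambda(Z')\qquad(|Z|\le\lambda r/2).$$
Together with (4.2), this has two consequences.

- Along a sequence $\lambda\to\infty$, the $G_\lambda$ converge locally uniformly to an entire $G$ with $|G|\le C(1+|Z|)^{2N}e^{-\xi\cdot y}$. By Liouville's theorem, $G=e^{i\xi\cdot z}p(Z)$ for a polynomial $p$ with $p(0)=1$.
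- On $\{\rho_\lambda=0\}\cap B_{\lambda r/2}$ we have $|G_\lambda|\le C(1+|Z|)^m$, with $C$ and $m$ independent of $\lambda$.

Let $E$ be the Banach space of bounded continuous CR functions on $M\cap B_{r/2}$. The functions $f_\lambda(Z)=G_\lambda(\lambda Z)$ belong to $E$, and $\|f_\lambda\|_E\le C\lambda^m$. Use $X=(x,w)\in\mathbb R^{d}$, $d=l+2n$, as coordinates on $M$.

Suppose $\xi\notin WF(f)$ for every $f\in E$. The cutoffs and cones in the definition of $WF$ can be taken from fixed countable families. By Baire's theorem there are a single cutoff $\chi$ equal to $1$ near $0$, an open cone $V\ni(\xi,0)$, and a constant $C$ such that
$$|\widehat{\chi f}(\eta)|\le C\|f\|_E\,|\eta|^{-m-d-1}\qquad(f\in E,\ \eta\in V).$$

Put $g_\lambda(X)=(\chi f_\lambda)(X/\lambda)$. Then $\widehat{g_\lambda}(\eta)=\lambda^d\,\widehat{\chi f_\lambda}(\lambda\eta)$ tends to $0$ locally uniformly on $V$.

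On the other hand, the two consequences above show that $g_\lambda\to e^{i\xi\cdot x}p(x,w)$ as tempered distributions. The Fourier transform of this limit is nonzero and is supported at $(\xi,0)\in V$. This contradiction proves (b).

### (d)⇒(c)

Let $A$ be an attached disc in $B_{r/2}$ with $A(1)=0$. Put $q_t=A(1-t)=O(t)$ and $A_t=A\circ\alpha_t-q_t$. Then $A_t$ is a disc in $B_r$ centred at $0$.

By (2.2), both $\|A\circ\alpha_t\|_\sigma$ and $\|A_t\|_\sigma$ are $O(t^{1/2})$. By (2.1), on $\mathbb T$,
$$\rho(A_t)=-t\nu(A)+O\big(t\,|A\circ\alpha_t|+t^2\big).$$
So (d) gives $-t\,\xi\cdot\nu(A)\le O(t^{3/2})$. Hence $\xi\cdot\nu(A)\ge0$.

### (c)⇒(d)

We may assume $r\le r_0$. Let $A_0$ be any disc in $B_{cr}$ with $A_0(1)=0$, and let $A$ be given by Lemma 5(ii). By (c) and (2.3), $\int\xi\cdot h(A)\,d\mu\ge0$. Also $\|A\|_\mu\le C\|A_0\|_\mu$, because $|\rho(Z)|\le2|Z|$. Hence (2.1) gives
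$$-\int\xi\cdot h(A_0)\,d\mu\le C\|A_0\|_\mu\|\rho(A_0)\|_\mu.\tag{4.3}$$

Now let $A_1$ be a disc in $B_{cr}$ with $A_1(0)=0$. Apply Lemma 6 to the three functions $\xi\cdot h(A_1)$, $|A_1|^2$ and $|\rho(A_1)|^2$. Use $A_0=A_1\circ\beta$ in (4.3) and let $\varepsilon\to0$. This gives
$$-\int\xi\cdot h(A_1)\,d\sigma\le C\|A_1\|_\sigma\|\rho(A_1)\|_\sigma .$$
The $y$-component of $A_1$ has mean zero, so the left side equals $\int\xi\cdot\rho(A_1)\,d\sigma$. This is (d), and Theorem 1 is proved. ∎

## 5. Wedges and hulls

**Proof of Corollary 2.** By (c), $\Sigma$ is the union of the polar cones
$$\Gamma_r^*=\{\xi:\ \xi\cdot v\ge0\text{ for all }v\in\Gamma_r\}.$$
These increase as $r\downarrow0$, so $\Sigma$ is convex. Together with (a)⇔(b) and (T1), this gives part 3.

A vector $v$ is interior to $\Gamma_r$ exactly when $\xi\cdot v>0$ for all $\xi\in\Gamma_r^*\setminus0$. Also $\Gamma_r=\mathbb R^l$ exactly when $\Gamma_r^*=\{0\}$. Parts 1 and 2 now follow from (T1). ∎

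**Proof of Theorem 3.** Let $q\in\widehat K_r$. By (T3) there are discs $A_j$ in $B_{2r}$ with centre $q$ and $\|\rho(A_j)\|_\sigma\to0$.

Lemma 5(i) gives attached discs in $B_{2r/c}$ whose $L^2$ distance to $A_j$ tends to $0$. Their centres tend to $q$. This proves part 1.

For part 2, apply (d) to $A_j-q$. Let $y_q$ be the $y$-coordinate of $q$. By (2.1),
$$\rho(A_j-q)=\rho(A_j)-y_q+O(r|q|).$$
In the limit we get $-\xi\cdot y_q\le Cr|q|$.

For part 3, suppose every $\widehat K_r$ contains a point $(-i\delta,0)$. Part 2 gives $1\notin\Sigma$, so all germs extend to $\{\rho<0\}$.

The converse is a category argument like that of [NP, §4]. Let $E$ be the closure of the polynomials in $C(K_r)$. For $j>1/r$, let $E_j$ be the Banach space of pairs $(f,F)$, where $f\in E$ and $F$ is a bounded continuous function on $\{\rho\le0\}\cap B_{1/j}$ that is holomorphic in the interior and equals $f$ on $M$.

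If all germs extend, the ranges of the projections $E_j\to E$ cover $E$. So one projection is onto and open. By boundary uniqueness, $|f(-i\delta,0)|\le C\sup_{K_r}|f|$ for all polynomials $f$ and all $0<\delta<1/j$. Applying this to powers of $f$ removes the constant. ∎

## 6. Criteria from homogeneous models

Call a continuous function $Q:\mathbb C^n\to\mathbb R$ with $Q(0)=0$ *supported* if it has a psh minorant vanishing at $0$. By (T3), this means that $\int Q(b)\,d\sigma\ge0$ for every disc $b$ in $\mathbb C^n$ with $b(0)=0$.

Suppose $Q$ is supported and homogeneous of degree $m$. Then its largest psh minorant $\phi$ is positively homogeneous of degree $m$. So $\theta\mapsto\phi(e^{i\theta}w)$ is $m$-trigonometrically convex, and [Le, Ch. I] gives
$$\phi(w)+\phi(e^{i\pi/m}w)\ge0.\tag{6.1}$$

The first criterion transfers extension from a weighted homogeneous model, such as the Bloom–Graham model. It needs no semirigidity.

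**Proposition 7.** *Give $w$ weight $1$ and $x_j$ an integer weight $m_j\ge2$. Suppose $h_j=P_j(x,w)$ plus terms of higher weight, where $P_j$ is homogeneous of weight $m_j$. Let $M_0=\{y=P\}$. For $\xi\ne0$, let $\xi^{\rm in}$ retain only the nonzero components of $\xi$ of least weight. If $\xi^{\rm in}\notin\Sigma(M_0)$, then $\xi\notin\Sigma(M)$.*

*In particular, if all CR germs on $M_0$ extend to a full neighbourhood, so do all CR germs on $M$.*

*Proof.* Let $\delta_t(z,w)=((t^{m_j}z_j)_j,\,tw)$. Then $\delta_t^{-1}M=\{y=h^t\}$, where $h^t\to P$ in $C^3$ on compact sets as $t\to0$. So Lemma 5 applies to these manifolds uniformly.

Take a small disc $A$ attached to $M_0$ with $A(1)=0$ and $\xi^{\rm in}\cdot\nu(A)<0$. Lemma 5(ii) gives uniformly bounded discs $A^t$ attached to $\delta_t^{-1}M$, with $A^t(1)=0$ and $\|A^t-A\|_\mu\to0$. By (2.1) and (2.3), $\nu(A^t)\to\nu(A)$.

The discs $\delta_tA^t$ are attached to $M$ and shrink to $0$. If $m$ is the weight of $\xi^{\rm in}$, then
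$$\xi\cdot\nu(\delta_tA^t)=t^m\big(\xi^{\rm in}\cdot\nu(A)+o(1)\big)<0 .$$
So (c) fails. ∎

*Remark.* Suppose that $\xi^{\rm in}\cdot P=Q(w)$ is independent of $x$ and is not supported. Lemma 6 gives a disc $w$ with $w(1)=0$ and $\int Q(w)\,d\mu<0$. Each $P_j$ involves only variables of lower weight, so successive harmonic conjugations complete $w$ to a disc attached to $M_0$. Its dilates show that $\xi^{\rm in}\notin\Sigma(M_0)$.

By (6.1), this applies when $Q$ is nonpositive and not identically zero on a sector of width greater than $\pi/m$ in a complex line. Applied to a section $M\cap(\mathbb C^l\times\mathbb C_{w_1})$, it gives the sector criterion of [BZ, Theorem 1.1], whose sign convention is opposite to ours.

The second criterion is necessary and sufficient except in borderline cases. For hypersurfaces in $\mathbb C^2$, compare [BF, FR].

**Proposition 8.** *Let $h=P(w)+O(|w|^{m+1}+|x||w|+|x|^2)$, where $P$ is an $\mathbb R^l$-valued homogeneous polynomial of degree $m\ge2$.*

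1. *If $\xi\in\Sigma$, then $\xi\cdot P$ is supported. The converse holds when $h=P$.*
2. *If $\xi\cdot P-c|w|^m$ is supported for some $c>0$, then $\xi\in\Sigma$.*

*Proof.* 1. Given a disc $b$ with $b(0)=0$, put $v=\int P(b)\,d\sigma$. Let $z$ be the disc with $z(0)=0$ and $\operatorname{Im}z=P(b)-v$ on $\mathbb T$. For $A_t=(t^mz,tb)$ we have $\rho(A_t)=-t^mv+O(t^{m+1})$ on $\mathbb T$. So (d) gives $\xi\cdot v\ge0$.

Conversely, let $h=P$ and let $\phi\le\xi\cdot P$ be psh with $\phi(0)=0$. Then $u_s=\phi(w)-\xi\cdot y$ satisfies (e).

2. Put $Q=\xi\cdot P-c|w|^m$. Let $A=(z,w)$ be an attached disc in $B_r$ with $A(1)=0$. Since $Q$ is supported, (2.2) gives
$$0\le\int Q\big(w\circ\alpha_t-w(1-t)\big)\,d\sigma=t\int Q(w)\,d\mu+o(t).$$
Hence $\int Q(w)\,d\mu\ge0$.

The Cayley transform takes $\mu$ to Lebesgue measure on $\mathbb R$, up to a constant. By M. Riesz's theorem, $\|x\|_p\le C_p\|y\|_p$ in $L^p(\mu)$ for $1<p<\infty$. Also $|y|\le C|w|^m+Cr|x|$ on $\mathbb T$. For small $r$ it follows that $\|x\|_p\le C\||w|^m\|_p$ for $p=2$ and for $p=m/(m-1)$.

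Put $J=\int|w|^m\,d\mu$. Since $|w|\le r$, we obtain
$$\int|x|^2d\mu\le Cr^mJ,\qquad\int|x||w|\,d\mu\le\|x\|_{m/(m-1)}\|w\|_m\le CrJ .$$
By (2.3), $\xi\cdot\nu(A)\ge(c-Cr)J\ge0$ for small $r$. This is (c). ∎

## 7. Proof of Theorem 4

### Finite jets do not determine the side

Put $P(w_1)=(|w_1|^2-\sqrt2\operatorname{Re}w_1^2)^2$. It is nonnegative and vanishes on the rays $\arg w_1=\pm\pi/8$. The circular mean of $-P$ is negative, so $-1\notin\Sigma$ by Proposition 8.

Fix $\varepsilon>0$. The polynomial $Q=P-\varepsilon^2|w_1|^4$ is negative on these two rays. By (6.1), it is not supported. So there is a scalar disc $b$ with $b(0)=0$ and $\int Q(b)\,d\sigma=-\delta<0$. Let $z$ be the disc with $\operatorname{Im}z=Q(b)$ on $\mathbb T$ and $z(0)=-i\delta$.

For each constant $w_2$ with $|w_2|=\varepsilon$, the disc $(t^4z,tb,w_2)$ is attached to $K_{2\varepsilon}$ when $t$ is small. Hence $\widehat K_{2\varepsilon}$ contains the circle $\{(-i\delta t^4,0,w_2):|w_2|=\varepsilon\}$, and therefore its centre. By Theorem 3, $1\notin\Sigma$. So $\Sigma=\{0\}$, and all germs extend to a full neighbourhood.

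Now let $h_k=P-|w_1|^4|w_2|^2+|w_2|^{2k}$. Put $\zeta=w_1^2$ and $\beta=2k/(k-1)\in(2,3]$. By Young's inequality,
$$h_k\ge(|\zeta|-\sqrt2\operatorname{Re}\zeta)^2-|\zeta|^\beta.\tag{7.1}$$
Choose $\Lambda>0$ with $\Lambda\cos(\beta\pi/4)<-1$. Let $\chi$ be a smooth function of $\arg\zeta$ that equals $1$ for $|\arg\zeta|\le2\pi/3$ and vanishes near the negative axis. Using the principal branch, define
$$\phi(\zeta)=\Lambda\chi\operatorname{Re}\zeta^\beta+\big((-\operatorname{Re}\zeta)^+\big)^2 .$$

For $|\arg\zeta|<2\pi/3$, this is a harmonic function plus a convex one. For $\operatorname{Re}\zeta<0$, its Laplacian is at least $2-C|\zeta|^{\beta-2}$. As $\phi$ is continuous, it is subharmonic near $0$.

The function $(|\zeta|-\sqrt2\operatorname{Re}\zeta)^2-((-\operatorname{Re}\zeta)^+)^2$ is nonnegative and homogeneous of degree $2$. It vanishes only on the rays $\arg\zeta=\pm\pi/4$. In a conic neighbourhood of these rays, $\Lambda\operatorname{Re}\zeta^\beta\le-|\zeta|^\beta$. Outside that neighbourhood, the terms of degree $2$ dominate near $0$.

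So (7.1) gives $\phi(w_1^2)\le h_k$ near $0$. Then $u_s=\phi(w_1^2)-y$ satisfies (e) for $\xi=1$. Hence some CR germ on $\{y=h_k\}$ does not extend to the lower side. ∎

### The side depends on an elliptic integral

Let $\omega=e^{i\pi/10}$, $0<a<1$ and $b\in\mathbb R$. Define homogeneous polynomials of degree $10$ by
$$Q_b=|w_1|^8(|w_2|^2-b|w_1|^2),$$
$$R_a=\Big[(\operatorname{Im}w_1)^8+\big(|w_2^2-aw_1^2|^2-|w_1|^4\big)^2\Big]\Big[(\operatorname{Im}\bar\omega w_1)^2+|w_2|^2\Big].$$
The polynomial $R_a$ is nonnegative, and its zero set is
$$S=\{(\lambda,\lambda t):\lambda\in\mathbb R,\ |t^2-a|=1\}\ \cup\ \{(\lambda\omega,0):\lambda\in\mathbb R\}.$$

Let $U$ be the Poisson integral of $|\tau+a|$. Then $H(t)=U(t^2-a)$ is harmonic on $\Omega=\{|t^2-a|<1\}$ and equals $|t|^2$ on $\partial\Omega$. Put
$$b_*(a)=\frac{H(0)}2=\frac{1-a^2}{2}\int\frac{d\sigma(\tau)}{|\tau+a|}=\frac{(1-a^2)\,\mathbf K(a)}{\pi},$$
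where $\mathbf K$ is the complete elliptic integral of the first kind.

**Claim.** *Consider the hypersurface $y=Q_b+\Lambda R_a$. If $b>b_*(a)$, all CR germs extend to the lower side, for every $\Lambda$. If $b<b_*(a)$, this fails for all large $\Lambda$.*

Suppose $Q_b+\Lambda R_a$ is supported, with largest psh minorant $\phi$. On $\partial\Omega$ we have $\phi(1,t)\le|t|^2-b$. Hence $\phi(1,0)\le H(0)-b$. Also $\phi(\omega,0)\le-b$. By (6.1), $b\le b_*(a)$. Proposition 8(1) now gives the first assertion.

Next suppose $b<b_*(a)$, and choose $0<\delta<b_*(a)-b$. By Fejér's theorem applied to $U$, there is a polynomial $g$ with $|\operatorname{Re}g-(H-b-\delta)|<\delta$ on $\overline\Omega$. Then
$$\operatorname{Re}g<|t|^2-b\ \text{ on }\partial\Omega,\qquad\operatorname{Re}g(0)>b .$$
The function $v=\operatorname{Re}\big(w_1^{10}g(w_2/w_1)\big)$ is pluriharmonic for $w_1\ne0$. Since $\omega^{10}=-1$, it satisfies $v<Q_b$ on $S\setminus0$.

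The strictly psh function $\psi=|w|^2-4\operatorname{Re}w_1^2$ is negative on $S\setminus0$ and positive on $\{w_1=0\}\setminus0$. On $\mathbb C^2\setminus0$ choose a smooth $\chi$, homogeneous of degree $0$, that equals $1$ near $\{\psi\le0\}$ and $0$ near $\{w_1=0\}$. Put
$$\phi=\chi v+C(\psi^+)^5 .$$
This function is homogeneous of degree $10$ and is psh in the interior of $\{\chi=1\}$. On the remaining compact part of the unit sphere, $(\psi^+)^5$ is strictly psh. So $\phi$ is psh on $\mathbb C^2$ when $C$ is large.

On $S\setminus0$ we have $\phi=v<Q_b$. By compactness of the sphere, for each large $\Lambda$ there is $c>0$ with $\phi+c|w|^{10}\le Q_b+\Lambda R_a$. Proposition 8(2) gives the second assertion of the Claim.

If the set in Theorem 4(2) were semialgebraic, the Claim and the Tarski–Seidenberg theorem would make $b_*$ a semialgebraic function. But as $a\uparrow1$,
$$b_*(a)\asymp(1-a)\log\frac1{1-a},$$
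whereas a positive semialgebraic function is asymptotic to a constant times a power of $1-a$. ∎

## 8. Locally integrable structures

Every smooth locally integrable structure has local coordinates $(x,w,\vartheta)\in\mathbb R^l\times\mathbb C^n\times\mathbb R^k$ in which its first integrals are $w$ and $z=x+ih(x,w,\vartheta)$, with $h(0)=0$ and $dh(0)=0$ [Tv]. Put $\rho=y-h$, and identify the manifold with $\{\rho=0\}\subset\mathbb C^N\times\mathbb R^k$.

A *disc* now means a smooth map $\overline\Delta\to\mathbb C^N\times\mathbb R^k$ whose $\mathbb C^N$-component is holomorphic. In (e), take $u_s$ to depend on $Z$ alone, replace $|Z|^2$ by $|Z|^2+|\vartheta|^2$, and require the inequality for all small $\vartheta$.

**Theorem 9.** *With these conventions, Theorem 1 holds for the solutions of every smooth locally integrable structure. In particular, the structure is hypocomplex at $0$ (every germ of solution is a holomorphic function of the first integrals) if and only if $\Gamma_r=\mathbb R^l$ for every small $r>0$.*

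*Proof.* The FBI criterion (T2), and the statements of (T1) other than the one about wedges, hold in this generality [BCT, Tv]. Sections 3 and 4 need only four changes.

1. In Lemma 5, give $\Psi$ the extra component $(1-|x|^2)\vartheta$, and keep $\vartheta_0$ fixed along with $w_0$. The function $k$ still vanishes when $z$ is a real unit vector.
2. In (a)⇒(d), the slices $X_\theta$ fix $(\operatorname{Im}w,\vartheta)$. Stokes' theorem moves the integral to any small value of $\vartheta$. So (4.1) becomes $u_k(Z)\le b_s(Z,\vartheta)+o(1)$.
3. In (d)⇒(e), apply (T3) on $B_{r/2}$ to $\min_{|\vartheta|\le r/2}b(Z,\vartheta)$. Along any disc, this minimum is approximated in $L^1(\sigma)$ by smooth choices of $\vartheta$ on $\mathbb T$. Each choice extends smoothly to $\overline\Delta$ with the same bound and with value $0$ at the centre.
4. In (e)⇒(b), use the coordinates $X=(x,w,\vartheta)$ and rescale $\vartheta$ together with $Z$. ∎
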